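\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\DD}{\mathcal D}
\newcommand{\JJ}{\mathcal J}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\UU}{\mathcal U}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}
\title[The Fila--King conjecture]{The Fila--King conjecture in all dimensions and without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

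\begin{abstract}
We classify the nonnegative global solutions of the energy critical heat equation
\[
u_t=\Delta u+u^{\frac{n+2}{n-2}}\quad\text{in }\R^n\times(0,\infty),\qquad n\ge3,
\]
whose initial values decay like $|x|^{-\gamma}$ with $\gamma>\frac{n-2}2$. No symmetry or smallness is assumed. Such a solution either decays like the linear heat flow or approaches a single bubble, and we determine the scale of this bubble. Every threshold solution is global and of the second kind. This proves the conjecture of Fila and King in every dimension and for every $\gamma$. For $n=4$ and $\gamma>2$, every threshold solution satisfies $\|u(\cdot,t)\|_\infty=c(\ln t+2\ln\ln t)+O(1)$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

The Fujita equation \cite{Fu} with the critical Sobolev exponent,
\begin{equation}\label{eq}
\begin{cases}u_t=\Delta u+u^p&\text{in }\R^n\times(0,T),\\ u(\cdot,0)=u_0\ge0&\text{in }\R^n,\end{cases}
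\qquad p=\frac{n+2}{n-2},\quad n\ge3,
\end{equation}
is the gradient flow of $E(u)=\frac12\int|\nabla u|^2-\frac1{p+1}\int u^{p+1}$. Its positive steady states are the Aubin--Talenti bubbles
\[
U_{\mu,\xi}(x)=\alpha\Big(\frac{\mu}{\mu^2+|x-\xi|^2}\Big)^m,\qquad m=\frac{n-2}2,\quad \alpha=(n(n-2))^{m/2}.
\]
Initial values are always bounded, and $T$ is the maximal existence time. See \cite{QSb} for the general theory.

When $T<\infty$, the blow-up is of type I if $(T-t)^{m/2}\|u(t)\|_\infty$ is bounded, and of type II otherwise. Sign-changing type II solutions exist in low dimensions, see for instance \cite{Sch}. For nonnegative solutions, type II blow-up has been excluded in the radial class \cite{FHV,MM} and for $n\ge7$ \cite{WW}.

The long time behavior is most delicate on the border between global existence and blow-up. Given $g\ge0$, let
\[
\kappa^*=\sup\{\kappa>0:\ \text{the solution with }u_0=\kappa g\text{ is global}\}.
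\]
The solution with $u_0=\kappa^*g$ is the \emph{threshold solution}. Fila and King \cite[Conjecture 1.1]{FK} considered positive radial $g$ such that $|x|^\gamma g(x)$ has a positive limit for some $\gamma>m$. On the basis of matched asymptotics they conjectured that the threshold solution is global and that $\|u(t)\|_\infty$ is asymptotic to a positive multiple of the function of $t$ shown in Table \ref{tab}.

Particular solutions with the predicted rates have been built by gluing. This was done by del Pino, Musso and Wei \cite{dPMW} for $n=3$, by Wei, Zhang and Zhou \cite{WZZ} for $n=4$ and $\gamma>2$, and by Li, Wei, Zhang and Zhou \cite{LWZZ} for $n=5$; see also \cite{WZ}. Those solutions start from specially prepared data, whereas the conjecture concerns every $g$. Quittner and Souplet \cite{QS} showed that for $n=3,4$ the threshold solutions of certain compactly supported, radially nonincreasing data are global and unbounded, without a rate.

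In other directions, the flow near one bubble has been classified for $n\ge7$ \cite{CMR} and $n=6$ \cite{Ha}. Soliton resolution for $\dot H^1$-bounded solutions is due to Aryan \cite{Ar1,Ar2}. Radial $\dot H^1$-bounded solutions were classified by K.~Kim and Merle \cite{KM} for $n\ge7$ and by Jeong and T.~Kim \cite{JK} for $n=6$; see \cite{KM2} for non-radial results with $n\ge7$. For $n=3,4,5$, T.~Kim \cite{Ki} proved that a radial $\dot H^1$-bounded solution has at most one bubble, and left the law of its scale open.

In this paper we prove the whole conjecture, and we remove the radial symmetry. Our only assumption is the following.
\begin{enumerate}
\item[(H)] The function $u_0$ is continuous, $u_0\ge0$, $u_0\not\equiv0$, and there is $\gamma>m$ such that, as $|x|\to\infty$,
\[
|x|^\gamma u_0(x)\to A\in(0,\infty)\ \text{ if }\gamma\le2,\qquad u_0(x)=O(|x|^{-\gamma})\ \text{ if }\gamma>2.
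\]
\end{enumerate}
Such data need not have finite energy.

\begin{theorem}\label{thm1}
Let $n\ge3$, assume {\rm(H)}, and suppose that $T=\infty$. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $u(t)\le Ce^{t\Delta}u_0$ for all $t>0$.
\item[(ii)] There are $C^1$ functions $\mu(t)>0$ and $\xi(t)\in\R^n$ such that, as $t\to\infty$,
\[
\|u(t)-U_{\mu(t),\xi(t)}\|_{p+1}+\mu(t)^m\|u(t)-U_{\mu(t),\xi(t)}\|_\infty\to0,
\]
and $\|u(t)\|_\infty\sim\alpha\mu(t)^{-m}$ is asymptotic to the corresponding entry of Table \ref{tab}.
\end{enumerate}
In case {\rm(ii)} with $\gamma>2$, the center $\xi(t)$ converges. If moreover $n=4$, then
\begin{equation}\label{second}
\|u(t)\|_\infty=c\,(\ln t+2\ln\ln t)+O(1).
\end{equation}
\end{theorem}

\begin{table}[h]
\renewcommand{\arraystretch}{2.3}
\begin{tabular}{c|c|c|c}
&$m<\gamma<2$&$\gamma=2$&$\gamma>2$\\\hline
$n=3$&$\dfrac{2^{\gamma-1}\sqrt{3\pi}}{A\,\Gamma(1-\frac\gamma2)}\,t^{\frac{\gamma-1}2}$&$\dfrac{2\sqrt{3\pi}}{A}\,\dfrac{\sqrt t}{\ln t}$&$c\sqrt t$\\
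$n=4$&$\dfrac{2^{\gamma+1}(\gamma-1)}{A\,\Gamma(1-\frac\gamma2)}\,t^{-\frac{2-\gamma}2}\ln t$&$\dfrac8A$&$c\ln t$\\
$n=5$&$\Big(\dfrac{315\pi^{3/2}(2-\gamma)}{2^{9-\gamma}A\,\Gamma(\frac{5-\gamma}2)}\Big)^3t^{-\frac{3(2-\gamma)}2}$&$\Big(\dfrac{315\pi}{32A\ln t}\Big)^3$&$c$\\
$n\ge6$&--&--&$c$
\end{tabular}
\medskip
\caption{Asymptotics of $\|u(t)\|_\infty$. The constant $c>0$ depends on $u_0$.}\label{tab}
\end{table}

The next theorem identifies the solutions of the second kind. Together with Theorem \ref{thm1} it gives the conjecture.

\begin{theorem}\label{thm2}
Let $n\ge3$ and let $g$ satisfy {\rm(H)}. Then $0<\kappa^*<\infty$, and the solution with $u_0=\kappa g$
\begin{itemize}
\item is global and satisfies {\rm(i)} if $\kappa<\kappa^*$;
\item is global and satisfies {\rm(ii)} if $\kappa=\kappa^*$;
\item blows up in finite time if $\kappa>\kappa^*$.
\end{itemize}
Moreover, if $u$ is any solution as in Theorem \ref{thm1}{\rm(ii)}, then every bounded initial value $\tilde u_0\ge u_0$ with $\tilde u_0\not\equiv u_0$ leads to finite time blow-up.
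\end{theorem}

Global existence at the threshold comes from a result that does not use (H).

\begin{theorem}\label{thm3}
Let $n\ge3$ and let $u\ge0$ solve \eqref{eq} with $T<\infty$. Then
\[
\int_{T/2}^T\sup_{x\in\R^n}\int_{B(x,1)}u_t^2\,dy\,dt=\infty.
\]
In particular, if $u_0\in\dot H^1$, then $E(u(t))\to-\infty$ as $t\to T$.
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The solutions of \cite[Theorem 1.1]{WZZ} fall under (ii), and \eqref{second} identifies the correction to the rate $\ln t$ that is only bounded there. By Theorem \ref{thm2} they are threshold solutions. This was asked in \cite{WZZ}, and was answered in \cite{QS} for radially nonincreasing data.
\item For $\gamma\le2$ the leading constant depends on $u_0$ only through $A$.
\item We do not recover the fine pointwise bounds for the remainder that the gluing constructions give for their particular solutions. Theorem \ref{thm3} does not address type II blow-up with unbounded energy.
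\end{itemize}
\end{remark}

The proof uses no approximate solution. It has three main ingredients.

The first is a monotonicity formula attached to a single bubble (Section \ref{sec-mono}). We test the equation of $u^\theta$, $0<\theta<1$, against the dilation kernel, which is positive outside the core of the bubble. There the convexity of $u^p$ gives the nonlinear terms a sign, whatever else the solution contains, and the concavity of $u^\theta$ produces a gradient term that absorbs the motion of the center. This formula excludes finite time bubbling, towers and pairs of bubbles.

The second is a virial identity (Section \ref{sec-energy}), related to the weighted energy of Giga and Kohn \cite{GK} and combined with Levine's concavity argument \cite{Le}. It confines all bubbles to a region much smaller than $|x|\le\sqrt t$ and leads to a power decay of the dissipation.

The third is a linear version of the same functional (Section \ref{sec-law}). It yields the non-local law for $\mu$ that underlies \cite{FK,dPMW,WZZ}. Testing against a suitably normalized dilation kernel, with errors controlled by the dissipation, follows the modulation analysis of \cite{CMR,KM,Ki,JK}.

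\medskip
\noindent\textbf{Notations:}
\begin{itemize}
\item $a\lesssim b$ means $a\le Cb$, $a\asymp b$ means $a\lesssim b\lesssim a$, and $a\sim b$ means $a/b\to1$. The letters $c$ and $\delta$ denote small positive constants that may change from line to line.
\item $\|\cdot\|_q$ is the norm of $L^q(\R^n)$, and $\UU=\{U_{\mu,\xi}\}$. Distances to $\UU$ are taken in $\dot H^1$.
\item Given $(\mu,\xi)$, we write $U=U_{\mu,\xi}$, $r=|x-\xi|$, $r_\mu=(\mu^2+r^2)^{1/2}$ and
\[
Y=r_\mu^{2-n},\quad \zeta=\frac{r^2-\mu^2}{r^2+\mu^2},\quad Z=\zeta Y,\quad \phi=u-U,\quad \NN=u^p-U^p-pU^{p-1}\phi .
\]
Thus $U=\alpha\mu^mY$, $\pp_\mu U=m\alpha\mu^{m-1}Z$, $\Delta Z+pU^{p-1}Z=0$ and $\int U^pZ=0$.
\item $D(t)=\sup_x\int_{B(x,\sqrt t)}u_t^2$ and $\ell(t)=\min\{t,T-t\}^{1/2}$.
\item For $\chi=\chi(r,t)$ we put $\DD\chi=\chi_t+\chi_{rr}+\frac{3-n}r\chi_r$. Since $rZ_r+(n-2)Z=-\mu\pp_\mu Z$,
\begin{equation}\label{comm}
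Z(\chi_t+\Delta\chi)+2\nabla Z\cdot\nabla\chi=Z\DD\chi-2\mu\,\pp_\mu Z\,\frac{\chi_r}r,\qquad |\pp_\mu Z|\lesssim\mu r_\mu^{-n}.
\end{equation}
\end{itemize}

\section{Energy and virial estimates}\label{sec-energy}

\subsection{Known results}
We use the following facts.

(F1) \cite{We,QSb} If $t+s<T$, then $e^{s\Delta}u(t)\le Cs^{-m/2}$. Hence the mean of $u(t)$ over any ball of radius $\lambda$ is at most $C\min\{\lambda,\sqrt{T-t}\}^{-m}$.

(F2) \cite{We,QSb} If $\|u(t)\|_{p+1}$ is small, then $T=\infty$ and $\|u(t+s)\|_\infty\le Cs^{-m/2}\|u(t)\|_{p+1}$. The function $w=|u-U_{1,0}|$ satisfies $w_t\le\Delta w+Cw+Cw^p$. By comparison and scaling it follows that, if $\|u(t)-U\|_{p+1}$ is small, then
\begin{equation}\label{smooth}
\|u(t+s)-U\|_\infty\le Cs^{-m/2}\|u(t)-U\|_{p+1},\qquad 0<s\le\mu^2 .
\end{equation}

(F3) Every nonnegative classical solution of $\Delta w+w^p=0$ in $\R^n$ is $0$ or belongs to $\UU$ \cite{CGS}. The bounded kernel of $\Delta+pU^{p-1}$ is spanned by $Z$ and the $\pp_jU$ \cite{Rey}. As a consequence, $\dist(w,\UU)\le C\|\Delta w+w^p\|_{\dot H^{-1}}$ for $w\ge0$ close to $\UU$; see \cite{CFM}.

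(F4) \cite{St} Let $w_k\ge0$ be bounded in $\dot H^1$ with $\|\Delta w_k+w_k^p\|_{\dot H^{-1}}\to0$. Along a subsequence, $w_k-\sum_{i=1}^NU_{\lambda_{ik},x_{ik}}\to0$ in $\dot H^1$ for some $N\ge0$, where $\frac{\lambda_{ik}}{\lambda_{jk}}+\frac{\lambda_{jk}}{\lambda_{ik}}+\frac{|x_{ik}-x_{jk}|^2}{\lambda_{ik}\lambda_{jk}}\to\infty$ for $i\ne j$.

\subsection{Removing the tail of the initial value}
Assume (H). If $\gamma\ge n$ we lower it to a number in $(\max\{2,m\},n)$. For $t\ge1$ put
\[
\Lambda(t)=1+\int_1^ts^{-\gamma/2}ds,\qquad L=\begin{cases}\Lambda^{1/(2-m)},&n\le5,\\1,&n\ge6,\end{cases}\qquad\omega=\frac{L^2}t .
\]
Then $L^{2-m}\asymp\Lambda$, $t^{-\gamma/2}\le\Lambda/t$, $tL'\lesssim L$, $\omega\lesssim t^{-\delta}$ and $\int_t^\infty\omega(s)\frac{ds}s\lesssim\omega(t)$.

Let $H$ solve \eqref{eq} with initial value $H_0=u_0\1_{\{|x|>R_0\}}$, and let $H_*=(R_0^2+t+|x|^2)^{-\gamma/2}$. We have $e^{t\Delta}H_0\lesssim H_*$, so $\int_0^\infty\|e^{t\Delta}H_0\|_\infty^{p-1}dt$ is small for large $R_0$. The supersolution $\vartheta(t)e^{t\Delta}H_0$, with $\vartheta'=\vartheta^p\|e^{t\Delta}H_0\|_\infty^{p-1}$ and $\vartheta(0)=1$, gives $H\le2e^{t\Delta}H_0$. By Lemma \ref{lem-der},
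\begin{equation}\label{Hest}
\bar H:=H+t|H_t|+\sqrt t|\nabla H|\le C_\epsilon H^{1-\epsilon}H_*^\epsilon\lesssim H_* ,
\end{equation}
with constants independent of $R_0$. In particular $\|H\|_{p+1}^2\lesssim t^{m-\gamma}$, and $t^{m-\gamma}\le\omega^{2-m}$ if $n\le5$.

The function $v=u-H$ is positive and has compactly supported initial value. So it has Gaussian decay in $x$, as do $v_t$, $\nabla v$ and $\nabla^2v$. It solves $v_t=\Delta v+f$, where
\[
f=(v+H)^p-H^p,\qquad F=\int_0^vf\,dv,\qquad F_H=(v+H)^p-H^p-pH^{p-1}v\ge0 .
\]
Set
\begin{align*}
z_0&=\int v^2,& b_0&=\int v_t^2,& S_0&=\int v^{p+1},& V_0&=\int\tfrac12|\nabla v|^2-F,\\
z_1&=\int|x|^2v^2,& b_1&=\int|x|^2v_t^2,& S_1&=z_0+\int|x|^2v^{p+1},& V_1&=\int|x|^2\big(\tfrac12|\nabla v|^2-F\big)-mz_0 .
\end{align*}

\subsection{A priori bounds for global solutions}
\begin{prop}\label{prop-virial}
Assume {\rm(H)} and $T=\infty$, and fix $R_0$ large. Then
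\begin{equation}\label{en}
\int_1^\infty b_0\le C\big(|V_0(1)|+z_0(1)\big),
\end{equation}
where $C$ depends only on $n$, $\gamma$ and an upper bound for $(1+|x|)^\gamma u_0$. Moreover $z_0=o(t)$, $V_0$ has a finite limit, $S_0\lesssim1+\sqrt{tb_0}$, and
\begin{equation}\label{vir}
\int_1^tb_1+\frac{z_1(t)}t+\frac1t\int_1^tS_1\lesssim L(t)^2 .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1. Identities.} By homogeneity $(p+1)F=vf+HF_H$, and $m(p+1)=n$. Together with $\int\Delta v\,(x\cdot\nabla v+mv)=0$ this gives $\int v_t(x\cdot\nabla v+mv)=-\int F_H(x\cdot\nabla H+mH)$. Therefore
\begin{equation}\label{Vder}
V_0'=-b_0-\int F_HH_t,\qquad V_1'=-b_1+\int F_H\big(2x\cdot\nabla H+2mH-|x|^2H_t\big).
\end{equation}
Fix $k\in(2,p+1)$. Then
\begin{align*}
\tfrac12z_0'+kV_0&=(\tfrac k2-1)\int|\nabla v|^2+\int(fv-kF),\\
\tfrac12z_1'+kV_1&=(\tfrac k2-1)\int|x|^2|\nabla v|^2+(n-km)z_0+\int|x|^2(fv-kF).
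\end{align*}

\textbf{Step 2. Error terms.} By homogeneity, $fv-kF\ge cv^{p+1}-CH^{p-1}v^2$. Also $F_H\lesssim H^{p-2}v^2+\1_{\{p>2\}}v^p$. So \eqref{Hest}, with $\epsilon<p-1$, gives
\begin{equation}\label{FH}
F_H\bar H\lesssim H_*^{p-1}v^2+\1_{\{p>2\}}H_*v^p .
\end{equation}
We have $H_*\le(R_0^2+t)^{-(\gamma-m)/2}(t+|x|^2)^{-m/2}$, and for $p>2$ Young's inequality gives
\[
(t+|x|^2)^{-m/2}v^p\le v^{p+1}+(t+|x|^2)^{-1}v^2 .
\]
Hence there is $h_0=\nu_0t^{-1-\delta}$, with $\nu_0\to0$ as $R_0\to\infty$, such that
\begin{gather*}
\tfrac12z_0'\ge-kV_0+cS_0-h_0z_0,\qquad V_0'\le-b_0+h_0(S_0+z_0/t),\\
\tfrac12z_1'\ge-kV_1+cS_1,\qquad V_1'\le-b_1+h_0S_1+C\1_{\{p>2\}}t^{-\gamma/2}\int v^p .
\end{gather*}
The last term comes from the region $|x|^2\le t$. For $p>2$, that is $n\le5$, and any $\epsilon>0$,
\begin{equation}\label{vp}
t^{-\gamma/2}\int v^p\le(2-m)\frac{L'}L\,z_0^{m/2}(L^2S_0)^{1-m/2}\le\epsilon\frac{L'}Lz_0+C_\epsilon LL'S_0 .
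\end{equation}

\textbf{Step 3. Energy.} Apply Lemma \ref{lem-ode} to $(z_0,b_0,S_0,V_0)$ with $h=h_0$ and $\sigma=0$. Then $\tilde V_0\ge0$ and $\tilde V_0'\le-\frac12b_0+Ch_0\tilde V_0$. So $\tilde V_0$ converges and \eqref{en} holds. Since $|(\sqrt{z_0})'|\le\sqrt{b_0}$, we get $z_0=o(t)$. Finally $S_0\lesssim|z_0'|+\tilde V_0\lesssim1+\sqrt{tb_0}$.

\textbf{Step 4. Virial.} Apply Lemma \ref{lem-ode} to $(z_1,b_1,S_1,V_1)$ with $h=h_0+\epsilon L'/L$, $\epsilon$ small, and $\sigma=CLL'S_0$. By Step 3,
\[
\int_1^tL'S_0\lesssim L+\Big(\int_1^tsL'(s)^2ds\Big)^{1/2}\lesssim L .
\]
Thus $\int_1^t\sigma\lesssim L^2$ and $\tilde V_1\ge-CL^2$. Gronwall's inequality gives $\tilde V_1\lesssim L(1+\int_1^t\sigma/L)\lesssim L^2$, and then $\int_1^tb_1\lesssim L^2$. Hence $z_1\le2z_1(1)+2t\int_1^tb_1\lesssim tL^2$. Integrating $cS_1\le\frac12z_1'+k\tilde V_1$ completes the proof.
\end{proof}

By \eqref{Hest} we have $D\le2b_0+Ct^{m-1-\gamma}$. So every global solution with (H) satisfies
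\begin{equation}\label{fin}
\int_1^TD(t)\,dt<\infty .
\end{equation}

\section{A monotonicity formula for bubbles}\label{sec-mono}

In Sections \ref{sec-mono} and \ref{sec-finite}, $u$ is any positive solution with $1<T\le\infty$ that satisfies \eqref{fin}.

\subsection{Modulation}
Fix a radial $\psi_0\in C_c^\infty(B_1)$ with $\psi_0\ge0$, $\psi_0\not\equiv0$, and put $\psi_j=y_j\psi_0$. We impose the orthogonality conditions
\begin{equation}\label{orth}
\int\phi\,\psi_j\Big(\frac{x-\xi}\mu\Big)dx=0,\qquad j=0,\dots,n .
\end{equation}
The pairings of the $\psi_j$ with $Z,\pp_1U,\dots,\pp_nU$ form an invertible diagonal matrix. So if a rescaling of $u(t)$ is close to $U_{1,0}$ in $L^1(B_2)$, the implicit function theorem gives unique nearby parameters satisfying \eqref{orth}. They are Lipschitz in $u(t)$ and $C^1$ in $t$. Differentiating \eqref{orth} we find, as long as $\mu\le\sqrt t$,
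\begin{equation}\label{mod}
|\mu'|+|\xi'|\le C\sqrt D,\qquad|\mu(t)-\mu(s)|+|\xi(t)-\xi(s)|\le C\Big((t-s)\int_s^tD\Big)^{1/2}.
\end{equation}

We call $(\mu,\xi)$ an \emph{$\ve$-bubble} at time $t$ if \eqref{orth} holds, $\mu\le\ve\ell(t)$, and $|\phi|\le\ve U$ for $r\le\mu/\ve$. An \emph{$\ve$-trajectory} is a $C^1$ curve of $\ve$-bubbles. For small $\ve$, an $\ve$-trajectory can be continued uniquely in both time directions as long as its points are $\ve/2$-bubbles.

Given $t_k\to T$, points $x_k$ and scales $\lambda_k=o(\ell(t_k))$, we write
\begin{equation}\label{resc}
u_k(y,s)=\lambda_k^mu(x_k+\lambda_ky,t_k+\lambda_k^2s).
\end{equation}

\begin{lemma}\label{lem-comp}
If the $u_k$ are locally uniformly bounded in $\R^n\times(-1,0]$, then a subsequence of $u_k(\cdot,0)$ converges locally uniformly to $0$ or to an element of $\UU$.
\end{lemma}
\begin{proof}
By \eqref{fin}, $\pp_su_k\to0$ in $L^2_{loc}$. Apply parabolic regularity and (F3).
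\end{proof}

A nonzero limit provides $o(1)$-bubbles at the times $t_k$. If the $(\lambda_k,x_k)$ are themselves $\ve$-bubbles, the limit is $U_{1,0}$ by \eqref{orth}, so they are in fact $o(1)$-bubbles.

Suppose that (H) holds and $T=\infty$. On an $\ve$-bubble $S_1\gtrsim\mu^2+|\xi|^2$. By \eqref{vir}, every subinterval of $[t,2t]$ of length $\sqrt tL$ contains a time with $S_1\lesssim\sqrt tL$. With \eqref{mod} we obtain
\begin{equation}\label{conf}
\mu^2+|\xi|^2\lesssim\sqrt tL\lesssim t^{1-\delta}\quad\text{for every $\ve$-trajectory defined on }[t,2t].
\end{equation}

\subsection{The formula}
Let $\theta=\frac34$ if $n\le4$ and $\theta=\frac14$ if $n\ge5$. Put $\beta=4-n+m\theta$. Then $0<\beta<2$ for $n\le4$. For $n\ge5$ we have $\beta<0$ and $Y^{2-\theta}\in L^1$.

For $n\le4$ we use a smooth cut-off $\chi(r,t)>0$ with rapidly decaying derivatives and $\chi(0,t)=1$. We require that, for some $K\ge1$ and some $\rho(t)\in[\mu/\ve,\sqrt{T-t}]$,
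\begin{equation}\label{chi}
\chi\le Ke^{-r/\rho},\qquad0\le-\chi_r\le Kr\rho^{-2}\chi,\qquad|\DD\chi|\le K\rho^{-2}\chi .
\end{equation}
For $n\ge5$ we take $\chi\equiv1$ and $\rho=\infty$. Define
\begin{gather*}
q=(u/Y)^\theta,\qquad q_0=(\alpha\mu^m)^\theta,\qquad\Xi=Y^\theta\pp_\mu(Y^{2-\theta}\zeta),\\
\MM=\int qY^2\chi,\qquad P=\int|\nabla\sqrt q|^2Y^2\chi,\qquad\JJ=\int qY^2\zeta\chi-c_1\mu^\beta .
\end{gather*}
The constant $c_1$ is determined by $\frac d{d\mu}(c_1\mu^\beta)=q_0\int\Xi$. By Lemma \ref{lem-der}, the derivatives of $u^\theta$ and $\nabla u^{\theta/2}$ that occur below are bounded on compact time intervals. This justifies the integrations by parts.

\begin{prop}\label{prop-mono}
There are $c_0,C_0>0$ depending only on $n$ such that, along any $\ve$-trajectory with $\ve\le\ve(n,K)$,
\begin{gather}
\int(\sqrt q-\sqrt{q_0})^2\,Y^2r_\mu^{-2}\chi\le C_0P,\label{hardy}\\
\JJ'\ge c_0P+\int qY^2\DD\chi-C\mu^\beta\rho^{-2}-CD\MM ,\label{mono}
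\end{gather}
where $C=C(n,K)$. If $n\le4$, then $\MM\le C\rho^\beta$, and $\mu^\beta/\MM\to0$, $\JJ/\MM\to1$ uniformly as $\ve\to0$. If $n\ge5$, then $-\JJ\asymp\MM\asymp\mu^\beta$.
\end{prop}

\begin{proof}
\textbf{Step 1. Size of the functionals.} By (F1), an annulus $r\asymp\lambda$ with $\mu\le\lambda\le\min\{\rho,\sqrt{T-t}\}$ contributes $O(\lambda^\beta)$ to $\MM$. The remaining annuli are summed using the decay of $\chi$, or that of $Y^{2-\theta}$ if $n\ge5$. Hence
\begin{equation}\label{core}
\int(q+q_0)Y^2\mu^2r_\mu^{-2}\chi\lesssim\mu^\beta .
\end{equation}
For $n\le4$ we get $\MM\lesssim\rho^\beta$ and $|\JJ-\MM|\lesssim\mu^\beta$. Moreover $\MM\gtrsim\mu^\beta\ln(1/\ve)$, because $Y\notin L^2$.

For $n\ge5$ the region $r>\mu/\ve$ contributes $O((\mu/\ve)^\beta)$. So, up to $o(\mu^\beta)$ as $\ve\to0$, the value of $\JJ$ is its value at $u=U$. That value is a multiple of $\mu^\beta$ with $\mu$-derivative $\frac{m\theta}\mu q_0\int Z^2>0$. It is negative since $\beta<0$.

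\textbf{Step 2. Hardy inequality.} On $r\le2\mu$ we have $\chi\ge\frac12$, and $\sqrt{q/q_0}-1$ and its gradient are comparable to $\phi/U$ and its gradient. The condition \eqref{orth} with $j=0$ and the Poincar\'e and trace inequalities control this region. For $r\ge\mu$, use $(n-2)r^{1-n}\chi\le-(r^{2-n}\chi)_r$, integrate by parts along rays and apply Cauchy--Schwarz. This proves \eqref{hardy}.

\textbf{Step 3. Variation of $u$.} With the parameters frozen,
\begin{gather*}
Y^{2-\theta}\pp_tu^\theta=\dv(Y^2\nabla q)+c_\theta Y^2|\nabla\sqrt q|^2+\theta qY^2(u^{p-1}-U^{p-1}),\qquad c_\theta=\tfrac{4(1-\theta)}\theta,\\
\dv(Y^2\nabla(\zeta\chi))=-(p-1)U^{p-1}Y^2\zeta\chi+\mathcal E,\qquad\mathcal E=Y(Z\Delta\chi+2\nabla Z\cdot\nabla\chi).
\end{gather*}
Multiply the first identity by $\zeta\chi$, replace $q$ by $q-q_0$ in the divergence term, and integrate by parts. With $j=1+(p-1)/\theta$ and $\Psi(s)=s^j-1-j(s-1)\ge0$, we obtain
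\begin{equation}\label{A1}
\int\pp_t(u^\theta)Y^{2-\theta}\zeta\chi=\int\Big(c_\theta|\nabla\sqrt q|^2+\theta q_0U^{p-1}\Psi(q/q_0)\Big)Y^2\zeta\chi+\int(q-q_0)\mathcal E .
\end{equation}
By \eqref{comm}, \eqref{chi} and \eqref{core},
\[
\int q\,\mathcal E+\int qY^2\zeta\chi_t=\int qY^2\DD\chi+O(\mu^\beta\rho^{-2}).
\]
Also $q_0\int\mathcal E=(p-1)q_0\int U^{p-1}Y^2\zeta(\chi-1)=O(\mu^\beta\rho^{-2})$.

In the first integral on the right of \eqref{A1} we have $\zeta\ge\frac35$ for $r\ge2\mu$. On $r\le2\mu$, the absolute value of that integral and the contribution to $P$ are both at most
\[
C\mu^{\beta-2}\int_{r<2\mu}(|\nabla\phi|^2+\mu^{-2}\phi^2)\lesssim\mu^\beta\Big(D+\mu^{-4}\int_{r<3\mu}\phi^2\Big),
\]
by the interior estimate for $\Delta\phi+pU^{p-1}\phi=u_t-\NN$. Apply Lemma \ref{lem-coer} with $R=\mu/(3\ve)$. By \eqref{hardy}, $\mu^{\beta-2}R^{-2}\int_{R<r<3R}\phi^2\le CP$. So the last display is at most $C\mu^\beta D+C\ve^2P$. For small $\ve$, the first integral in \eqref{A1} is therefore at least $\frac12c_\theta P-C\mu^\beta D$.

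\textbf{Step 4. Variation of the parameters.} The terms of $\JJ'$ containing $\mu'$ are
\[
\mu'q_0\int\Xi(\chi-1)+\mu'\int(q-q_0)\Xi\chi,\qquad|\Xi|\lesssim\mu r_\mu^{-2}Y^2 .
\]
The first is $O(|\mu'|\mu^\beta/\rho)$. The second is $O(|\mu'|(P\mu^\beta)^{1/2})$ by Cauchy--Schwarz, \eqref{hardy} and \eqref{core}.

The term containing $\xi'$ is $-\xi'\cdot\int qY^\theta\nabla(Y^{2-\theta}\zeta\chi)=\xi'\cdot\int K_1\nabla q$, where
\[
K_1(r)=Y^2\zeta\chi+\int_r^\infty(Y^\theta)_rY^{2-\theta}\zeta\chi\,dr .
\]
Since $\chi$ decreases, $|K_1|\lesssim Y^2\chi$. So this term is $O(|\xi'|(P\MM)^{1/2})$. Now \eqref{mod} and Young's inequality give \eqref{mono}.
\end{proof}

\begin{corollary}\label{cor-harn}
Let $n\le4$, let $\ve$ be small, and put $\sigma_0=m\theta/4$. Let $t_1<t_2<T_1\le T$ with $T_1$ finite, and set $\tau=T_1-t$, $\tau_i=T_1-t_i$ and $\chi=e^{-r^2/4\tau}$. Along an $\ve$-trajectory on $[t_1,t_2]$ with $\mu\le\ve\sqrt\tau$,
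\begin{equation}\label{harn}
\mu(t_1)^\beta\lesssim\MM(t_1)\lesssim(\tau_1/\tau_2)^{\beta/2-\sigma_0}\MM(t_2)\lesssim\tau_1^{\beta/2}(\tau_2/\tau_1)^{\sigma_0}.
\end{equation}
If $T=\infty$, every $\ve$-trajectory on a half line satisfies, for large $t$,
\begin{equation}\label{lower}
\mu(t)\ge t^{-C},\qquad\int uY\gtrsim t^{-1/6}.
\end{equation}
\end{corollary}
\begin{proof}
Here $\rho^2=\tau$ and $\DD\chi=-\frac{4-n}{2\tau}\chi$. So \eqref{mono} gives $\JJ'\ge-(\frac{4-n}2+\sigma_0)\JJ/\tau-CD\JJ$. Since $\frac{4-n}2+\sigma_0=\frac\beta2-\sigma_0$, this proves \eqref{harn}.

For \eqref{lower}, fix $t_1$ large and let $t_2=t$. The choice $T_1=t+(2\mu(t)/\ve)^2$ is allowed by \eqref{mod}, and it gives the first bound. The choice $T_1=2t$ gives $1\lesssim\MM(t)\le(\int uY)^{3/4}(\int Y^2\chi)^{1/4}$. As $\int Y^2\chi\lesssim\sqrt t$, the second bound follows.
\end{proof}

From now on $\ve$ is fixed so small that Corollary \ref{cor-harn} holds if $n\le4$, and Proposition \ref{prop-mono} holds if $n\ge5$.

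\section{Excluding finite time blow-up: proof of Theorem \ref{thm3}}\label{sec-finite}

Let $\lambda(t)=\|u(t)\|_\infty^{-1/m}$. After a rescaling, Theorem \ref{thm3} says that \eqref{fin} implies $T=\infty$.

Suppose that $T<\infty$. Comparison with the ODE gives $\lambda\lesssim\sqrt{T-t}$. If also $\lambda\gtrsim\sqrt{T-t}$, rescale as in \eqref{resc} with $\lambda_k=\sqrt{T-t_k}$ around almost maximum points. The limit is nonzero, independent of $s$ by \eqref{fin}, and at most $C(1-s)^{-m/2}$ for all $s<0$. This is absurd. So there are $t_k\to T$ with
\begin{equation}\label{rec}
\frac{\lambda(t_k)}{\sqrt{T-t_k}}=\min_{1\le t\le t_k}\frac{\lambda(t)}{\sqrt{T-t}}\to0 .
\end{equation}
In particular $\lambda(t)\ge\lambda(t_k)$ for $1\le t\le t_k$. By Lemma \ref{lem-comp} there are $o(1)$-bubbles at the times $t_k$ with $\mu\asymp\lambda(t_k)$. We shall follow them backward in time.

\subsection{Dimensions three and four}
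The next lemma excludes towers of bubbles. It holds for $T\le\infty$.

\begin{lemma}\label{lem-tower}
Let $n\le4$, and let $u_k$ be as in \eqref{resc} with $\liminf\int_{B_1}u_k(y,0)^\theta dy>0$. Then a subsequence of $u_k(\cdot,0)$ converges locally uniformly to an element of $\UU$.
\end{lemma}

\begin{proof}
Call an $\ve$-bubble \emph{bad} if it is not an $\ve/2$-bubble.

\textbf{Step 1.} Assume in addition that, for some $A_k\to\infty$, there is no bad bubble with $\mu\le\lambda_k/2$ and $|t-t_k|\le A_k\lambda_k^2$. By Lemma \ref{lem-comp} it suffices to show that the $u_k$ are locally bounded in $\R^n\times\R$.

Suppose they are not. The doubling lemma \cite[Lemma 5.1]{PQS} gives a bounded sequence $(y_k,s_k)$ with $M_k=u_k(y_k,s_k)\to\infty$, such that $u_k\le2^mM_k$ on parabolic neighborhoods of $(y_k,s_k)$ of size much larger than $M_k^{-1/m}$. By Lemma \ref{lem-comp}, $u_k$ has an $o(1)$-bubble at time $s_k$ with scale $o(1)$ and bounded center. By our assumption and \eqref{mod}, it continues to an $\ve$-trajectory on any bounded interval of $s$, still with scale $o(1)$ and bounded center.

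Apply \eqref{harn}, which is scale invariant, on $[0,1-\tau_2]$ with $T_1=1$. For each fixed $\tau_2$ and large $k$ it gives
\[
\int_{B_1}u_k(y,0)^\theta dy\lesssim\MM(0)\lesssim\tau_2^{\sigma_0}.
\]
This is a contradiction for small $\tau_2$.

\textbf{Step 2.} We claim that there is no sequence of bad bubbles with $t_k\to T$ and $\mu_k=o(\ell(t_k))$. Given one, choose $A_k\to\infty$ with $A_k\mu_k^2=o(\ell(t_k)^2)$. If there is a bad bubble of scale at most $\mu_k/2$ within time $A_k\mu_k^2$ of $t_k$, replace the $k$-th bubble by it, and repeat. The time moves by at most $\frac43A_k\mu_k^2$ in total. The process stops because $u$ is bounded on compact time intervals. Step 1 applies to the resulting sequence with $\lambda_k=\mu_k$. So it consists of $o(1)$-bubbles, a contradiction.

By the claim, the extra assumption of Step 1 always holds.
\end{proof}

By Step 2 there are $\ve_1>0$ and $t_0<T$ such that
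\begin{equation}\label{improve}
\text{every $\ve$-bubble with $t\ge t_0$ and $\mu\le\ve_1\ell(t)$ is an $\ve/2$-bubble.}
\end{equation}
Now let $T<\infty$, and take $t_0$ close to $T$. By \eqref{mod} and \eqref{improve}, the bubbles at the times \eqref{rec} continue backward to $t_0$. Then \eqref{harn} with $T_1=T$ gives $\mu(t_0)^\beta\lesssim(T-t_k)^{\sigma_0}\to0$. This contradicts $\mu(t_0)\gtrsim\lambda(t_0)$, and proves Theorem \ref{thm3} for $n\le4$.

\subsection{Dimensions five and higher}
Here the same argument also gives an upper bound for global solutions.

\begin{prop}\label{prop-high}
Let $n\ge5$. Then $T=\infty$. If {\rm(H)} holds, then $\|u(t)\|_\infty\lesssim L(t)^{-m}$.
\end{prop}

\begin{proof}
If $T<\infty$, take $t_k$ from \eqref{rec} and put $\lambda_k(t)\equiv\lambda(t_k)$. If $T=\infty$ and the bound fails, choose $t_k\to\infty$ with $\epsilon_k=\lambda(t_k)/L(t_k)=\min_{[1,t_k]}\lambda/L\to0$, and put $\lambda_k(t)=\epsilon_kL(t)$. In both cases $\lambda\ge\lambda_k$ on $[1,t_k]$, and $\lambda_k=o(\ell)$ uniformly there. Lemma \ref{lem-comp} has two consequences.
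\begin{itemize}
\item There is an $o(1)$-bubble at time $t_k$ with $\mu\asymp\lambda_k(t_k)$.
\item For each $K'$ there is $t_0<T$ such that, for large $k$, every $\ve$-bubble with $t\in[t_0,t_k]$ and $\mu\le K'\lambda_k(t)$ is an $\ve/2$-bubble.
\end{itemize}
Follow the bubble backward on the maximal interval $[t',t_k]\subset[t_0,t_k]$ on which $\mu\le K'\lambda_k$. It suffices to prove that $\mu\le C\lambda_k$ there, with $C$ independent of $K'$. Indeed, for $K'>C$ we then get $t'=t_0$ and $\lambda(t_0)\lesssim\mu(t_0)\to0$, which is absurd.

Let $\hat\mu=(-\JJ)^{1/\beta}\asymp\mu$. By \eqref{mono},
\begin{equation}\label{muhat}
(\ln\hat\mu)'\ge c\mu^{-\beta}P-CD .
\end{equation}
Hence $\mu(t)\lesssim\mu(t_k)$. This is enough if $T<\infty$ or if $L$ is bounded.

It remains to treat $n=5$ and $\gamma\le2$. For large $K'$ the previous bound gives $t'\le t_k/2$. So $|\xi|\le\sqrt t$ on $[t',t_k]$ by \eqref{conf}. By (H), $u\ge e^{t\Delta}u_0\gtrsim t^{-\gamma/2}$ for $r\le2\sqrt t$. Let $R^3=C_1\mu^{3/2}t^{\gamma/2}$ with $C_1$ large. Then $\mu\le R\le\sqrt t$, because $L^{3/2}t^{\gamma/2}\lesssim t^{3/2}$. Also $u\ge2U$ for $R\le r\le2R$. So \eqref{hardy} gives $P\gtrsim q_0R^{-3}\asymp\mu^{\beta-1/2}t^{-\gamma/2}$, and \eqref{muhat} becomes
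\[
(\hat\mu^{1/2})'\ge ct^{-\gamma/2}-CD\hat\mu^{1/2}.
\]
For large $k$ we conclude that
\[
\mu(t)^{1/2}\le C\epsilon_k^{1/2}\Lambda(t_k)-c\big(\Lambda(t_k)-\Lambda(t)\big)\le C\epsilon_k^{1/2}\Lambda(t)=C\lambda_k(t)^{1/2}.\qedhere
\]
\end{proof}

This completes the proof of Theorem \ref{thm3}. Its last assertion follows from the energy identity.

\section{Global solutions carry at most one bubble}

In this section and the next we assume (H) and $T=\infty$.

\subsection{Excluding two bubbles in low dimensions}
\begin{lemma}\label{lem-two}
If $n\le4$, there do not exist two distinct $\ve$-trajectories on a half line $[t_0,\infty)$.
\end{lemma}

\begin{proof}
Let $(\mu_i,\xi_i)$, $i=1,2$, be distinct trajectories. By uniqueness they never coincide. By \eqref{conf} and Lemma \ref{lem-tower}, both consist of $o(1)$-bubbles as $t\to\infty$. Hence $d=|\xi_1-\xi_2|$ satisfies $d/(\mu_1+\mu_2)\to\infty$. Otherwise the two rescaled profiles would have the same limit along a sequence, contradicting the local uniqueness in \eqref{orth}.

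By \eqref{conf}, $d^2\le t^{1-2\delta}$ on $[t,2t]$ for some $\delta>0$. On this interval take
\[
\rho^2=t^{1-\delta},\qquad\chi=\exp\big(a-\sqrt{a^2+r^2/\rho^2}\big),
\]
with a small constant $a>0$. Then \eqref{chi} holds with $K=K(a)$, and
\[
\DD\chi\ge\chi_{rr}\ge\frac\chi{\rho^2}-\frac{2a\chi}{a^2\rho^2+r^2}.
\]

On the annulus $\Omega=\{2d\le|x-\xi_1|\le3d\}$ we have $Y_1\asymp Y_2\asymp d^{2-n}$ and $\chi_i\asymp1$. Moreover
\[
|\nabla\ln q_1|+|\nabla\ln q_2|\ge\theta|\nabla\ln(Y_1/Y_2)|\gtrsim1/d .
\]
Therefore $d^{-2}\int_\Omega q_iY_i^2\lesssim P_1+P_2$. With \eqref{hardy} this gives $q_{0,i}\,d^{2-n}\lesssim P_1+P_2$. Using \eqref{hardy} again, and \eqref{lower},
\[
\int\frac{q_iY_i^2\chi_i}{a^2\rho^2+|x-\xi_i|^2}\lesssim P_i+q_{0,i}(a\rho)^{2-n}\ln t\lesssim P_1+P_2
\]
for large $t$, with constants independent of $a$. Fix $a$ so small that $c_0(P_1+P_2)$ absorbs these terms in \eqref{mono}. Since $\mu_i^\beta=o(\MM_i)$,
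\[
(\JJ_1+\JJ_2)'\ge\big(\tfrac12\rho^{-2}-CD\big)(\JJ_1+\JJ_2)\quad\text{on }[t,2t].
\]
So $\JJ_1+\JJ_2$ grows by a factor of at least $c\exp(t^\delta/2)$. This contradicts $t^{-C}\le\JJ_i\le C\rho^\beta$.
\end{proof}

\subsection{The dichotomy}
Whenever $S_0$ is bounded,
\begin{equation}\label{PS}
\|\Delta v+v^p\|_{\dot H^{-1}}^2\lesssim b_1+z_0/t+\omega .
\end{equation}
Indeed, $\Delta v+v^p=v_t-(f-v^p)$, and $\|v_t\|_{\dot H^{-1}}^2\lesssim b_1$ by Hardy's inequality. Also $0\le f-v^p\lesssim vH^{p-1}+\1_{\{p>2\}}v^{p-1}H$. In $L^{2n/(n+2)}$, the first term is at most $\|v\|_2\|H^{p-1}\|_n\lesssim\sqrt{z_0/t}$. For $n=4,5$ the second is at most $\|v\|_2\|v\|_{p+1}^{p-2}\|H\|_{2n/(n-4)}\lesssim\sqrt{z_0/t}$. For $n=3$ it is at most $\|v\|_6^4\|H\|_6\lesssim\omega^{3/4}$. We note also that $V_0\le E(v)$, and that $E(v)-V_0\to0$ along times where $S_0$ is bounded.

\begin{prop}\label{prop-dich}
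Either $u\le Ce^{t\Delta}u_0$, or $\dist(v(t),\UU)\to0$ as $t\to\infty$.
\end{prop}

\begin{proof}
\textbf{Step 1. A sequence of times.} By Proposition \ref{prop-virial} there are $t_k\in[2^k,2^{k+1}]$ at which $b_1\lesssim\omega$, $S_1\lesssim L^2$ and $t_kb_0\lesssim1$. Then $S_0$ and $\|\nabla v\|_2$ are bounded at these times. By \eqref{PS}, (F4) applies to $v(t_k)$. The bound on $S_1$ gives $\lambda_{ik}+|x_{ik}|\lesssim L(t_k)$.

We claim that $N\le1$. If $n\ge5$, Proposition \ref{prop-high} gives $\lambda_{ik}\gtrsim L(t_k)$, so no two bubbles can separate as in (F4). If $n\le4$, Lemma \ref{lem-tower} turns each of the $N$ profiles into an $o(1)$-bubble. For large $k$, each of these continues to $[t_k,\infty)$ by \eqref{mod} and \eqref{improve}. So the claim follows from Lemma \ref{lem-two}.

If $N=0$, then $\|u(t_k)\|_{p+1}\to0$, and (F2) gives $\|u(t)\|_\infty^{p-1}=o(1/t)$. By comparison, $u\lesssim t^\epsilon e^{t\Delta}u_0\lesssim t^{\epsilon-\gamma/2}$ for every $\epsilon>0$. Hence $\|u\|_\infty^{p-1}$ is integrable in time, and $u\le Ce^{t\Delta}u_0$.

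\textbf{Step 2. All times.} Let $N=1$. Then $V_0\to E(U)$. If the conclusion fails, then by continuity there are a small $\delta_1>0$ and $t_k'\to\infty$ with $\dist(v(t_k'),\UU)=\delta_1$. Rescale as in \eqref{resc} at the times $t'_k$, around almost closest bubbles. Their scales are $O(\|v\|_2)=o(\sqrt{t_k'})$.

By \eqref{smooth} and \eqref{fin}, a subsequence of the $u_k$ converges on $\R^n\times(0,1]$ to a steady state $\tilde U$, and $u_k(\cdot,0)\to\tilde U$ in $L^2_{loc}$. So the rescalings $v_k$ of $v(t_k')$ converge weakly to $\tilde U$. As $\delta_1$ is small, $\tilde U\ne0$, and hence $\tilde U\in\UU$. Since $\|\nabla(v_k-\tilde U)\|_2\lesssim\delta_1$, the Brezis--Lieb lemma and Sobolev's inequality give
\[
E(v_k)\ge E(\tilde U)+\tfrac14\|\nabla(v_k-\tilde U)\|_2^2+o(1).
\]
But $E(v_k)\to E(\tilde U)$. So $\dist(v(t_k'),\UU)\to0$, a contradiction.
\end{proof}

\subsection{Estimates in the one-bubble case}
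Suppose from now on that $\dist(v,\UU)\to0$, and define $(\mu,\xi)(t)$ by \eqref{orth}. Then
\[
\|\phi\|_{p+1}\lesssim\dist(v,\UU)+\|H\|_{p+1}\to0,\qquad\mu\lesssim\|v\|_2=o(\sqrt t).
\]
Put
\[
Q=\int_{r<\sqrt t}\phi^2r_\mu^{-4},\qquad\Omega=D+t^{-1}\|\phi\|_{p+1}^2+L^2t^{-2}.
\]

\begin{prop}\label{prop-one}
For every $\eta>0$, as $t\to\infty$,
\begin{gather}
|\phi|\le o(1)\min\{r_\mu,\sqrt t\}^{-m},\label{ptw}\\
\|v\|_2\lesssim L,\qquad t^{-C}\le\mu=o(L)\ \text{ if }n\le4,\qquad\mu\asymp L\ \text{ if }n\ge5,\label{size}\\
\int_t^{2t}\Omega\lesssim\omega+t^{m-\gamma},\qquad Q\le C_\eta t^\eta\,\Omega .\label{Q}
\end{gather}
If $n\le4$, then also
\begin{equation}\label{hold}
|\mu(s)-\mu(t)|\lesssim\big(\omega(t)(t-s)\big)^{1/2},\qquad t/2\le s\le t .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{mod} and \eqref{smooth}, applied from time $t-\mu(t)^2/2$, we have $\|\phi\|_\infty=o(\mu^{-m})$. Next let $r/\mu\to\infty$ and $R=\frac14\min\{r,\sqrt t\}$. By \eqref{mod}, $\|u(s)\|_{L^{p+1}(B(x,R))}\to0$ uniformly for $s\in[t-R^2,t]$. This forces $R^mu(x,t)\to0$. Otherwise a rescaling around doubling points would converge locally uniformly to a nonzero function with zero $L^{p+1}$ norm. This proves \eqref{ptw}. In particular $(\mu,\xi)$ is an $\ve$-trajectory for large $t$.

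By (F3), \eqref{PS} and \eqref{vir}, $\int_t^{2t}\dist(v,\UU)^2\lesssim L^2$. By \eqref{FH} and \eqref{vp}, $\int F_H|H_t|\lesssim t^{-2}(z_0+L^2)$. Since $V_0(t)-E(U)\le E(v)-E(U)\lesssim\dist(v,\UU)^2$, integrating \eqref{Vder} gives
\[
\int_t^\infty b_0\lesssim\dist(v(t),\UU)^2+\omega(t).
\]
Averaging in $t$ yields $\int_t^\infty b_0\lesssim\omega(t)$. This proves the first bound in \eqref{Q}, and \eqref{hold} follows from \eqref{mod}. With \eqref{vir} it also gives $\|v(t)\|_2\lesssim L$ for all large $t$. Hence $\mu\lesssim L$, and $\mu=o(L)$ for $n\le4$ because $U\notin L^2$. The lower bounds for $\mu$ are \eqref{lower} and Proposition \ref{prop-high}. Finally, Lemma \ref{lem-coer} with $R=\sqrt t$, H\"older's inequality and $\mu\ge t^{-C}$ give the bound for $Q$.
\end{proof}

\section{The scaling and translation parameters: proof of Theorem \ref{thm1}}\label{sec-law}

By Propositions \ref{prop-dich} and \ref{prop-one}, it remains to find the asymptotics of $\mu$ and $\xi$ in the one-bubble case.

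\subsection{A linear functional}
Fix a final time $T_1$. At time $s<T_1$ put $\tau=T_1-s$ and $\chi=X(r^2/4\tau)$, where
\[
X(z)=e^{-z}\ \text{ if }n\le4,\qquad X(z)=\frac1{\Gamma(m)}\int_z^\infty a^{m-1}e^{-a}da\ \text{ if }n\ge5 .
\]
Then $\DD\chi=-\chi/2\tau$ for $n=3$, and $\DD\chi=0$ for $n\ge4$. Define
\[
I(s)=I(s;T_1)=\int uZ\chi-G(\mu),\qquad G'(\mu)=\int U\pp_\mu Z .
\]
We take for $G$ a multiple of $\mu^{2-m}$ if $n\ne6$, and of $\ln\mu$ if $n=6$. By \eqref{comm},
\begin{equation}\label{Ider}
I'=\int uZ\DD\chi+\mathcal C+\mathcal R,
\end{equation}
where
\begin{align*}
\mathcal C&=-2\int u\,\mu\pp_\mu Z\,\frac{\chi_r}r-(p-1)\int U^pZ(\chi-1),\\
\mathcal R&=\int\NN Z\chi-\xi'\cdot\int u\nabla(Z\chi)+\mu'\int\phi\,\pp_\mu Z\,\chi+\mu'\int U\pp_\mu Z\,(\chi-1).
\end{align*}
Let $w=\min\{1,\tau/s\}^{1/2}$ if $n=3$, and $w=1$ otherwise.

\begin{lemma}\label{lem-R}
There are $\eta>0$ and a function $\varrho\ge0$, both independent of $T_1$, such that for large $s$ with $\mu(s)^2\le\tau$,
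\[
|\mathcal R|\le s^{-\eta}\mu^{2-m}\tau^{-1}+w\,\Lambda(T_1)\varrho(s).
\]
Moreover $\int_t^\infty\varrho\lesssim t^{-\delta}$, and $\int_t^\infty\varrho\lesssim\omega(t)^{1/5}$ if $n\le5$.
\end{lemma}

\begin{proof}
Let $\chi_1=e^{-r^2/8\tau}$. Then $|Z|\chi\lesssim r_\mu^{2-n}\chi_1$ and $|\nabla(Z\chi)|+|\pp_\mu Z|\chi\lesssim r_\mu^{1-n}\chi_1$. By symmetry, $u$ may be replaced by $\phi$ on $r<\sqrt s$ in the term with $\xi'$. The last term of $\mathcal R$ is at most
\[
C|\mu'|\mu^{2-m}\tau^{-1/2}\le s^{-\eta}\mu^{2-m}\tau^{-1}+Cs^\eta\mu^{2-m}D .
\]

\emph{The region $r<\sqrt s$.} If $n\le5$, then $\NN\lesssim r_\mu^{m-2}\phi^2$ by \eqref{ptw}. So, with $\varsigma=\min\{s,\tau\}^{1-m/2}\le ws^{1-m/2}$,
\[
\int_{r<\sqrt s}\NN|Z|\chi\lesssim\varsigma Q,\qquad\int_{r<\sqrt s}|\phi|r_\mu^{1-n}\chi_1\lesssim\varsigma Q^{1/2}.
\]
If $n\ge6$, then $\NN\lesssim U^{p-2}\phi^2$ and $\mu\asymp1$. The same bounds hold with $\varsigma=\ln s$.

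\emph{The region $r>\sqrt s$.} Here $\chi_1\lesssim we^{-r^2/16\tau}$, and $H\lesssim r^{-\gamma}$ by \eqref{conf}. H\"older's inequality and \eqref{size} give
\begin{gather*}
\int_{r>\sqrt s}\NN|Z|\chi\lesssim ws^{-m/2}\|\phi\|_{p+1}^{\min\{2,p\}},\qquad\int_{r>\sqrt s}\big(vr^{1-n}+\mu|\phi|r^{-n}\big)\chi_1\lesssim wLs^{-m/2},\\
\int_{r>\sqrt s}Hr^{1-n}\chi_1\lesssim ws^{-1/2}\Lambda(T_1).
\end{gather*}

Now use \eqref{mod} and \eqref{Q}. For $n\le5$ we may take
\[
\varrho=C\Lambda(s)^{-1}s^{1-m/2+\eta}\,\Omega+C(D/s)^{1/2}.
\]
Since $\Lambda^{-1}s^{1-m/2}=\omega^{m/2-1}$ and $\int_t^{2t}\Omega\lesssim\omega+\omega^{2-m}$, we get
\[
\int_t^{2t}\varrho\lesssim t^\eta(\omega^{m/2}+\omega^{1-m/2})\lesssim t^\eta\omega^{1/4}.
\]
Take $\eta$ small and sum over dyadic intervals. For $n\ge6$ we may take $\varrho=Cs^{2\eta}\Omega+Cs^{-1}\|\phi\|_{p+1}^p+C(D/s)^{1/2}$. Then $\int_t^{2t}\varrho\lesssim t^{-\delta}$ for small $\eta$.
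\end{proof}

\subsection{The leading order of $\mu$}
Define
\[
\Theta(t)=\begin{cases}4\pi^{3/2}\alpha\sqrt{t\mu(t)},&n=3,\\ \pi^2\alpha\,\mu(t)\ln(t/L^2),&n=4,\\ \int UZ-G(\mu(t)),&n\ge5.\end{cases}
\]
We claim that for every large $t_1$,
\begin{equation}\label{claim}
\limsup_{t\to\infty}\frac{|\Theta(t)-I(t_1;t)|}{\Lambda(t)}\le C\int_{t_1}^\infty\varrho .
\end{equation}

We first describe $I(t_1;t)$ as $t\to\infty$. If $\gamma>2$, it converges to $I_*(t_1)=\int u(t_1)Z-G(\mu(t_1))$. If $\gamma\le2$, Duhamel's formula gives $|x|^\gamma u(x,t_1)\to A$, so
\begin{equation}\label{Phi}
I(t_1;t)\sim|S^{n-1}|A\,\Phi(t),\qquad\Phi(t)=\int_1^\infty r^{1-\gamma}X(r^2/4t)\,dr\asymp\Lambda(t).
\end{equation}
In both cases, replacing $t$ by $T_1\sim t$ changes $I(t_1;t)$ by $o(\Lambda)$. To prove \eqref{claim} we integrate \eqref{Ider} over $[t_1,t]$ with a suitable $T_1\sim t$.

\textbf{Dimension three.} Take $T_1=t+R^2\mu(t)^2$ with $R$ large. By \eqref{mod}, $\mu(s)^2\le\tau$ on $[t_1,t]$. H\"older's inequality gives $|\mathcal C|\lesssim\mu^{3/2}/\tau$. Also $\tau^{-1/2}w\lesssim T_1^{-1/2}$. Therefore
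\[
\big|(\tau^{-1/2}I)'\big|\lesssim\mu^{3/2}\tau^{-3/2}+T_1^{-1/2}\Lambda(T_1)\varrho .
\]
Fix a small $\epsilon>0$. Use \eqref{hold} where $t-s\le\epsilon t$, and $\mu=o(L)$ elsewhere. As $L^{3/2}=\Lambda$, this gives
\[
\int_{t_1}^t\mu^{3/2}\tau^{-3/2}ds\le CR^{-1}\mu(t)^{1/2}+\big(C\epsilon^{1/4}+o(1)\big)t^{-1/2}\Lambda(t).
\]
At $s=t$, since $\|\phi\|_6\to0$,
\[
\tau^{-1/2}I(t)=4\pi^{3/2}\alpha\,\mu(t)^{1/2}\big(1+O(R^{-1})+o(1)\big).
\]
Multiplying by $\sqrt t$, we first get $\Theta\lesssim\Lambda$. Then \eqref{claim} follows on letting $R\to\infty$ and $\epsilon\to0$.

\textbf{Dimension four.} Here $L=\Lambda$. Take $T_1=t+L(t)^2$. Applying \eqref{Ider} to the steady state $U$ shows that $\mathcal C$, with $U$ in place of $u$, equals $\int UZ\chi_s$. Computing this integral gives
\begin{equation}\label{C4}
\mathcal C=-\frac{\pi^2\alpha\mu}\tau+O\Big(\frac{\mu^2}{\tau^{3/2}}+\frac{\mu^2}\tau\int|\phi|r_\mu^{-4}\Big),\qquad\int|\phi|r_\mu^{-4}\lesssim\frac{\|\phi\|_4}\mu .
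\end{equation}
At $s=t$ we have $|I(t)|\lesssim\mu\ln(L/\mu)+L\|\phi\|_4=o(L)$. Since $\mu=o(L)$, for fixed $\epsilon$ the interval $[t_1,(1-\epsilon)t]$ contributes $o(L)$ to $\int\mu\,\tau^{-1}ds$. On the rest of $[t_1,t]$, \eqref{hold} gives
\[
\int_{(1-\epsilon)t}^t\frac{\mu(s)}\tau ds=\mu(t)\ln\frac t{L^2}+O(\sqrt\epsilon L)+o(L).
\]
On this last interval $I'=-(\pi^2\alpha+o(1))\mu/\tau+O(\Lambda(T_1)\varrho)$, and $|I'|\lesssim\mu/\tau+\Lambda(T_1)\varrho$ everywhere. This proves \eqref{claim}.

\textbf{Dimensions $n\ge5$.} Take $T_1=t+\sqrt tL(t)$. Now $|\chi_r|\lesssim r^2\tau^{-3/2}$. So H\"older's inequality gives $|\mathcal C|\lesssim\mu^{3-m}\tau^{-3/2}$, whose integral over $[t_1,t]$ is $o(\Lambda)$. So is the integral of $s^{-\eta}\mu^{2-m}/\tau$. At $s=t$ we have $\int HY\chi\lesssim\tau t^{-\gamma/2}=o(\Lambda)$. By \eqref{size} and \eqref{ptw}, the rescalings of $v$ converge weakly in $L^2$ to $U_{1,0}$. Since $Z\in L^2$, it follows that $\int vZ\chi=\int UZ+o(\Lambda)$. Hence $I(t)=\Theta(t)+o(\Lambda)$, and \eqref{claim} follows.

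For $n\ge5$, $\Theta$ is a strictly increasing function of $\mu$, with derivative $\int Z\pp_\mu U=m\alpha\mu^{m-1}\int Z^2$. For $n=5$,
\[
\mu\int Z^2=\tfrac12|S^4|\big(B(\tfrac52,\tfrac12)-4B(\tfrac72,\tfrac32)\big)=\tfrac{7\pi}{64}|S^4|,\qquad\text{so}\qquad\Theta=\tfrac{21\pi}{64}|S^4|\alpha\,\mu^{1/2}.
\]

\textbf{The case $\gamma\le2$.} Letting $t_1\to\infty$ in \eqref{claim} gives $\Theta\sim|S^{n-1}|A\Phi$. For $\gamma=2$ we have $\Phi\sim\frac12\ln t$. For $\gamma<2$,
\[
\Phi\sim2^{1-\gamma}\Gamma(1-\tfrac\gamma2)\,t^{1-\gamma/2}\quad(n=3,4),\qquad\Phi\sim\frac{\Gamma(\frac{5-\gamma}2)}{\Gamma(\frac32)}\,\frac{(4t)^{1-\gamma/2}}{2-\gamma}\quad(n=5).
\]
For $n=4$ we also have $\ln(t/L^2)\sim(\gamma-1)\ln t$. Since $\|u\|_\infty\sim\alpha\mu^{-m}$ by \eqref{ptw}, we obtain the first two columns of Table \ref{tab}.

\textbf{The case $\gamma>2$.} By \eqref{claim}, $\Theta$ has a finite limit $\Theta_\infty$. If $n\ge5$, then $\mu\asymp1$, so $\mu$ converges to a positive number. If $n\le4$, then
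\begin{equation}\label{Istar}
|\Theta_\infty-I_*(t_1)|\lesssim t_1^{-1/5}.
\end{equation}
Moreover $I_*=\int uY+O(\mu^{2-m})$, and $\mu^{2-m}=o(\int uY)$ because $Y\notin L^2$. By \eqref{lower}, $I_*(t_1)\gtrsim t_1^{-1/6}$. Taking $t_1$ large shows that $\Theta_\infty>0$. This gives the last column of Table \ref{tab}.

\subsection{The next order in dimension four}
Let $n=4$ and $\gamma>2$. Then $\mu\asymp1/\ln t$ and $\int_t^{2t}(Q+D)\le t^{-3/4}$. So every unit interval far out contains a time $t$ with $Q(t)\le t^{-1/2}$. For such $t$, take $T_1=t+1$ and $t_1=t^{1/4}$. Then
\[
I(t)=2\pi^2\alpha\mu\ln(1/\mu)+O(\mu).
\]
We have $1-\chi\lesssim\min\{1,r^2/t\}$ at time $t_1$, and $\|(1+r)v(t_1)\|_2\lesssim t_1^{1/2}$ by \eqref{vir}. Hence
\[
|I(t_1)-I_*(t_1)|\lesssim t^{-1/4}\int v(t_1)r^{-3/2}+t^{1-\gamma/2}\lesssim t^{-\delta}.
\]
In \eqref{C4} we now use $\int|\phi|r_\mu^{-4}\lesssim(Q\ln s)^{1/2}+s^{-1/2}$. Integrating \eqref{Ider} and using \eqref{Istar}, we find
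\[
2\mu(t)\ln\frac1{\mu(t)}+\int_{t/2}^t\frac{\mu(s)\,ds}{t+1-s}=\frac{\Theta_\infty}{\pi^2\alpha}+O\Big(\frac1{\ln t}\Big).
\]
Let $\epsilon(t)$ be the oscillation of $\mu$ on $[t/2,t]$. By \eqref{hold}, the integral equals $\mu(t)\ln t+O(\mu+\epsilon|\ln\epsilon|)$. Also $\mu$ changes by $O(t^{-1/2})$ in unit time, so the resulting relation holds for all large $t$. The bound $\epsilon\lesssim1/\ln t$ gives $\mu\ln t=\Theta_\infty/(\pi^2\alpha)+O(\ln\ln t/\ln t)$. Hence $\epsilon\lesssim\ln\ln t/(\ln t)^2$. Inserting this bound, we obtain
\[
\alpha/\mu=c\,(\ln t+2\ln\ln t)+O(1),\qquad c=\pi^2\alpha^2/\Theta_\infty .
\]

Finally, on $B(\xi(t),2\mu(t))\times[t-\mu(t)^2,t]$ the function $u-U_{\mu(t),\xi(t)}$ solves a linear heat equation with potential $O(\mu^{-2})$. Its $L^2$ norm there is $O(t^{-1/4})$. So $\phi(t)=O(t^{-1/5})$ on $r\le\mu$. By \eqref{ptw} the maximum of $u(t)$ is attained in this ball. This proves \eqref{second}.

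\subsection{Convergence of $\xi$}
Let $\gamma>2$, $\Psi=\pp_jU$ and $e_0=\int\Psi^2$, which does not depend on $(\mu,\xi)$. If $n\ge4$, then
\[
\frac d{dt}\int u\Psi-e_0\xi_j'=\int\NN\Psi+\mu'\int u\,\pp_\mu\Psi-\xi'\cdot\int\phi\nabla\Psi .
\]
Since $\mu\lesssim1$, we have $|\Psi|\lesssim r_\mu^{2-n}$, $|\pp_\mu\Psi|\lesssim r_\mu^{1-n}$ and $|\nabla\Psi|\lesssim\mu r_\mu^{-n}$. Also $\pp_\mu\Psi$ is odd about $\xi$. So the proof of Lemma \ref{lem-R}, with $\chi\equiv1$, bounds the right side by $C\varrho$. Moreover $\int u\Psi=\int\phi\Psi\to0$. For $n\ge5$ this follows from H\"older's inequality. For $n=4$ use \eqref{ptw} and $\mu\ln t\lesssim1$ on $r<\sqrt t$, and \eqref{size} and \eqref{Hest} outside. Hence $\xi_j$ converges.

If $n=3$, take a fixed cut-off $\chi_0(r)$ that equals $1$ for $r\le1$ and $0$ for $r\ge2$. The same computation gives
\[
\Big|\frac d{dt}\int u\Psi\chi_0-e_0\xi_j'\Big|\lesssim\mu^{-1/2}(Q+D)+\mu^{1/2}(Q+D)^{1/2},\qquad\Big|\int u\Psi\chi_0\Big|\lesssim\mu^{1/2}.
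\]
Here $\mu\asymp1/t$ and $\int_t^{2t}(Q+D)\le t^{-3/4}$. So the first right side is integrable, and $\xi_j$ converges. The proof of Theorem \ref{thm1} is complete.\qed

\section{Threshold solutions: proof of Theorem \ref{thm2}}

We begin with the last assertion. Suppose that the solution $\tilde u$ with initial value $\tilde u_0$ is global. Then $w=\tilde u-u$ is positive and satisfies $w_t\ge\Delta w+pu^{p-1}w$. Approximating $U_{1,0}$ in $\dot H^1$, we find $\psi\in C_c^\infty$ with $\int\psi^2=1$ and $p\int U_{1,0}^{p-1}\psi^2>\int|\nabla\psi|^2$. Let
\[
\Upsilon(t)=\int\psi(y)^2\ln w(\xi+\mu y,t)\,dy .
\]
Use $\Delta w/w=\Delta\ln w+|\nabla\ln w|^2$, integrate by parts and complete the square. For large $t$ this gives
\[
\Upsilon'\ge p\int u^{p-1}\psi^2dy-\int\Big|\frac{\nabla\psi}\mu-\frac12(\xi'+\mu'y)\psi\Big|^2dy\ge\frac c{\mu^2}-CD .
\]
Since $\mu^2\lesssim t^{1-\delta}$, we get $\Upsilon\ge ct^\delta$. But Jensen's inequality and (F1) for $\tilde u$ give $\Upsilon\le\ln(C\mu^{-m})\lesssim\ln t$. This is a contradiction.

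Now let $u_\kappa$ be the solution with initial value $\kappa g$. By (F2) and (F1), $0<\kappa^*<\infty$. By comparison, $u_\kappa$ is global for $\kappa<\kappa^*$. After a rescaling we may assume that $u_{\kappa^*}$ exists beyond $t=1$. We can use the same $R_0$ for all $\kappa\in[\kappa^*/2,\kappa^*)$. Then \eqref{en} bounds $\int_1^\infty D$ uniformly in $\kappa$. By continuous dependence and Fatou's lemma, $u_{\kappa^*}$ satisfies \eqref{fin}. So it is global by Theorem \ref{thm3}.

If $u_{\kappa^*}$ satisfied (i), then $\|u_{\kappa^*}(t)\|_{p+1}\to0$. By continuous dependence and (F2), $u_\kappa$ would be global for some $\kappa>\kappa^*$, which is impossible. So $u_{\kappa^*}$ satisfies (ii). For $\kappa<\kappa^*$, $u_\kappa$ cannot satisfy (ii), because $u_{\kappa^*}$ would then blow up by the first part of the proof. So it satisfies (i).\qed

\appendix
\section{Two linear estimates}

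\begin{lemma}\label{lem-der}
Let $w\ge0$ solve \eqref{eq} with initial value $w_0$. Suppose that $w(s)\le Ke^{s\Delta}w_0$ and $sw(s)^{p-1}\le K$ for $0<s\le t$. Then for $0<\epsilon<1$, at time $t$,
\[
t|w_t|+t|\nabla^2w|+\sqrt t|\nabla w|\le C(\epsilon,K)\,w^{1-\epsilon}(e^{2t\Delta}w_0)^\epsilon .
\]
\end{lemma}
\begin{proof}
Let $G_t$ be the heat kernel. For $t/2\le s\le t$ and $|y-x|\le\sqrt t$,
\[
G_s(y-z)\le C_\epsilon G_t(x-z)^{1-\epsilon}G_{2t}(x-z)^\epsilon .
\]
By H\"older's inequality and $w\ge e^{t\Delta}w_0$, it follows that $w(y,s)\lesssim w(x,t)^{1-\epsilon}(e^{2t\Delta}w_0(x))^\epsilon$ on this cylinder. Now apply the interior H\"older and Schauder estimates.
\end{proof}

\begin{lemma}\label{lem-coer}
For $0<\eta<\frac12$ there is $\ve_\eta>0$ with the following property. If \eqref{orth} holds, $R\ge3\mu$, and $|\phi|\le\ve_\eta r_\mu^{-m}$ for $r\le3R$, then
\[
\int_{r<R}\frac{\mu^{2\eta}\phi^2}{r_\mu^{4+2\eta}}\le C_\eta\int_{r<3R}u_t^2+C_\eta R^{-4}\int_{R<r<3R}\phi^2 .
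\]
\end{lemma}
\begin{proof}
We may assume $\mu=1$ and $\xi=0$. Put $\mathcal L=\Delta+pU^{p-1}$. We first show that
\begin{equation}\label{rell}
\|r_1^{-2-\eta}\psi\|_2\le C_\eta\|r_1^{-\eta}\mathcal L\psi\|_2\quad\text{for all $\psi\in C_c^2$ orthogonal to }\psi_0,\dots,\psi_n .
\end{equation}
Let $a=2+\eta-n/2$, which is less than $1$ and is not an integer. For $\psi$ supported away from $0$, write $\psi=r^a\tilde\psi(\ln r,\cdot)$. On spherical harmonics of degree $l$, the operator $r^{2-a}\Delta$ acts on $\tilde\psi$ as the Fourier multiplier $(a+i\sigma-l)(a+i\sigma+n-2+l)$. This is bounded away from zero, so $\|r^{-2-\eta}\psi\|_2\lesssim\|r^{-\eta}\Delta\psi\|_2$. Since $U^{p-1}=O(r^{-4})$, a cut-off and interior estimates give \eqref{rell} with an extra term $C\|\psi\|_{L^2(B_{R_1})}$, for a fixed $R_1$.

If \eqref{rell} failed, compactness would give $\psi\ne0$ with $\mathcal L\psi=0$, $r_1^{-2-\eta}\psi\in L^2$ and $\psi\perp\psi_j$. For $l\ge2$, the regular solution of degree $l$ is unbounded by (F3), so it grows like $r^l$. It cannot occur in $\psi$, because $a<1$. Thus $\psi$ is a combination of $Z$ and the $\pp_jU$, and orthogonality gives $\psi=0$. This proves \eqref{rell}.

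Apply \eqref{rell} to $\phi$ times a cut-off that equals $1$ for $r\le3R/2$ and $0$ for $r\ge2R$. We have $\mathcal L\phi=u_t-\NN$, and $|\NN|\le o(1)r_1^{-2}|\phi|$ as $\ve_\eta\to0$. So the term $\NN$ is absorbed. The commutator terms are bounded by Caccioppoli's inequality on $R<r<3R$.
\end{proof}

\section{A concavity lemma}

\begin{lemma}\label{lem-ode}
Given $k>2$ and $c\in(0,1)$, there are $\nu>0$ and $N>2$ with the following property. Let $z>0$ and $V$ be $C^1$ on $[1,\infty)$. Let $b,S,h,\sigma\ge0$ be continuous, with $h\le\nu^2/t$ and
\[
(z')^2\le4zb,\qquad\tfrac12z'\ge-kV+cS-\nu z/t,\qquad V'\le-b+h(S+z/t)+\sigma .
\]
Then $\tilde V=V+\nu z/t$ satisfies
\[
cS\le\tfrac12z'+k\tilde V,\qquad\tilde V'\le-\tfrac12b+\tfrac kch\tilde V+\sigma,\qquad\tilde V(t)\ge-\int_t^{Nt}\sigma .
\]
\end{lemma}
\begin{proof}
Choose $\nu<\min\{c,\frac1{18}\}$ with $(1-9\nu)k/2\ge1+\nu$, and let $N=3+\nu^{-2}$. The first inequality is immediate. Insert it in the inequality for $V'$, and use $\frac{3\nu}{2t}|z'|\le9\nu b+\frac{\nu z}{4t^2}$. This gives
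\[
\tilde V'\le-(1-9\nu)b-\frac{\nu z}{2t^2}+\frac kch\tilde V+\sigma ,
\]
which implies the second inequality.

Suppose the third fails at $t_1$, and put $W=-\tilde V-\int_t^{Nt_1}\sigma$ on $[t_1,Nt_1]$. Then $W(t_1)>0$. While $W>0$ we have $W'\ge(1-9\nu)b+\frac{\nu z}{2t^2}$, so $W$ stays positive. Also $x:=z'/W\ge2k$. Hence $w=z/W>0$ satisfies
\[
w'\le x-\frac{1-9\nu}4x^2-\frac{\nu w^2}{2t^2}\le-4\nu-\frac{\nu w^2}{2t^2}.
\]
The last term gives $w(2t_1)\le4t_1/\nu$. The term $-4\nu$ then forces $w$ to vanish before $Nt_1$, a contradiction.
\end{proof}

\end{document}
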